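\documentclass{amsart}
\usepackage{amssymb}
\usepackage{algorithm}
\usepackage{algorithmic}

\newcommand{\RK}{\mbox{\sc RK}}
\newcommand{\ARK}{\mbox{\sc ARK}}
\newcommand{\CG}{\mbox{\sc CG}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The linear-measurement complexity of $Ax=b$]{The Linear-Measurement Complexity of $Ax=b$ and the Optimality of Accelerated Kaczmarz}
\author{Claude}
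\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove matching lower bounds for solving $Ax=b$ that hold for every randomized algorithm which learns about $A$ by adaptively measuring linear functions of its entries. Time and memory are unrestricted. For $n\times n$ matrices with condition number $C\le\kappa\le cn/\log n$, the number of measurements needed for root-mean-square error $\epsilon$ is $\Theta(\min\{n^2,n\kappa\log(1/\epsilon)\})$. For positive definite matrices it is $\Theta(n\sqrt{\kappa}\log(1/\epsilon))$ once $n\ge C\kappa^{3/2}\log(n/\epsilon)$. In high dimension, both bounds also hold for algorithms that succeed with probability $1/2$. A matrix-vector product is $n$ measurements, so these results strengthen the known matrix-vector lower bounds. In the stated range, they show that the accelerated randomized Kaczmarz ($\ARK$) algorithm is optimal among all methods based on inner products of rows, and that accelerated coordinate descent and accelerated derivative-free search are optimal already on quadratics.
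\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Let
\begin{equation} \label{eq:problem}
Ax=b
\end{equation}
be a consistent system in which $A\in\R^{m\times n}$ has rows $a_i^T$ of unit length, and let $\lambda>0$ be a lower bound on the nonzero eigenvalues of $A^TA$. A step of the randomized Kaczmarz ($\RK$) algorithm replaces $x$ by $x-(a_i^Tx-b_i)a_i$ for a random index $i$. It takes $O(m\lambda^{-1}\log(1/\epsilon))$ steps to reduce the root-mean-square error by a factor $\epsilon$ \cite{SV09}. By adding momentum, Liu and Wright \cite{LW16} obtained the accelerated algorithm $\ARK$, which needs only
\begin{equation} \label{eq:ark}
O\big(m\lambda^{-1/2}\log(1/\epsilon)\big)
\end{equation}
steps. Each step of either algorithm evaluates a single inner product. We ask whether \eqref{eq:ark} can be improved by a better use of those inner products.

The analogous question for the conjugate gradient ($\CG$) method has been answered. No randomized algorithm that accesses $A$ through matrix-vector products improves on the worst-case rate of $\CG$ by more than a constant factor \cite{DEM26}. That theorem says little about $\ARK$. An algorithm that adapts after every scalar can use $m$ different vectors in the time of one matrix-vector product, and this freedom is useful: for some spectra, row and coordinate methods beat every matrix-vector algorithm \cite{DLNR24}.

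We show that it cannot improve the worst-case rate. We allow an algorithm to ask, one at a time, for the exact value of \emph{any} linear function of the entries of the matrix. For an $n\times n$ system with condition number $\kappa$, we prove that the mean-square relative error after $t$ such measurements is at least
\[
\exp\Big(-C\,\frac{t+n}{n\kappa}\Big)\quad\text{in general},\qquad
\exp\Big(-C\,\frac{t+n}{n\sqrt{\kappa}}\Big)\quad\text{for positive definite matrices}.
\]
The first bound holds until a constant fraction of all $n^2$ measurements has been made, for $\kappa$ up to $cn/\log n$. The second holds in a smaller range. Applied to the Gram matrix $AA^T$, it shows that \eqref{eq:ark} is optimal.

The proof takes $A$ to be a shifted Gaussian Hermitian matrix. However the measurements are chosen, the part of the matrix that they reveal has small Frobenius norm. A matrix of small Frobenius norm has a characteristic polynomial with rapidly decaying coefficients. It follows that certain Hermite coefficients of the characteristic polynomial of the full matrix are almost uncorrelated with anything the algorithm can output. An exact computation shows that they are correlated with the solution.

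Section~\ref{sec:algorithms} defines the algorithms that we cover. Section~\ref{sec:rate} states the lower bounds, compares them with $\CG$, $\ARK$, and coordinate methods, and lists what remains open. The two main proofs are in the appendices.

\subsection{Notation}

\begin{itemize}
\item[-] $c$ and $C$ are positive absolute constants, which may differ between statements. Logarithms are natural, and dimensions are at least $2$.
\item[-] $\|X\|$ and $\|X\|_F$ are the spectral and Frobenius norms, and $\|x\|_A^2=x^TAx$.
\item[-] $\|Y\|_{L^2}=(\E\|Y\|^2)^{1/2}$ for a random scalar, vector, or matrix $Y$.
\item[-] $\adj X$ is the adjugate of $X$, and $e_1$ is the first basis vector. We write $z-X$ for $zI-X$.
\item[-] $x^*$ is the solution of \eqref{eq:problem} of least norm, and $\hat x$ is the output of an algorithm.
\end{itemize}

\section{Related Work}

Nesterov \cite{Nes12} introduced accelerated randomized coordinate descent, on which the analysis of $\ARK$ is based. Lee and Sidford \cite{LS13} gave an efficient implementation and applied it to Kaczmarz methods. Nonuniform sampling was optimized in \cite{AQRY16,NSt17}. Nesterov and Spokoiny \cite{NSp17} obtained an accelerated rate from function values alone.

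Nemirovsky \cite{Nem92} proved the optimality of Krylov methods among deterministic matrix-vector algorithms. Simchowitz \cite{Sim18} and Braverman et al.\ \cite{BHSW20} proved lower bounds for randomized ones, using random matrices as hard instances. Derezi\'nski, Epperly, and Meyer \cite{DEM26} established the tight bound of $\Omega(\kappa\log(1/\epsilon))$ products, and Shamir \cite{Sha26} gave a short proof. These are the closest earlier results. For queries of the form $u^TAv$ they give $\Omega(\kappa\log(1/\epsilon))$, which is smaller than our bound by a factor $n$. They do not apply to general linear measurements.

Lan and Zhou \cite{LZ18} and Hannah, Feng, and Yin \cite{HFY19} proved lower bounds for incremental and block coordinate methods whose iterates obey a span condition. Arjevani and Shamir \cite{AS16} treated oblivious linear schemes. Woodworth and Srebro \cite{WS16} removed such restrictions for finite sums, but their hard instances for randomized algorithms are not quadratic. Sharan, Sidford, and Valiant \cite{SSV19} studied a different restriction, that of limited memory. Queries $u^TAv$ were studied by Rashtchian, Woodruff, and Zhu \cite{RWZ20}. Kacham and Woodruff \cite{KW23} bounded the number of rounds of general linear measurements needed for low-rank recovery. We know of no earlier lower bound of order $n\sqrt{\kappa}$ for unrestricted randomized algorithms on quadratics, even when only partial derivatives may be queried.

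Several of our tools are standard. Testing against a function that is nearly orthogonal to every short decision tree is a form of the polynomial method \cite{NSz94}. The Wick transform is classical \cite{Jan97}. So are the Hermite identities for Gaussian matrices that we use \cite{AGZ10,MSS22}. Bordenave, Chafa\"{\i}, and Garc\'{\i}a-Zelada \cite{BCG22} controlled a random matrix $X$ through the function $\det(I-uX)$. The identification of Wick powers with Chebyshev polynomials comes from free probability \cite{BS98}. The new step is the use of these tools against adaptive measurements, in Lemmas~\ref{lem:hidden} and~\ref{lem:power}.

\section{Algorithms} \label{sec:algorithms}

A \emph{measurement} of $A\in\R^{n\times n}$ is the number $\tr(Q^TA)$, for a real matrix $Q$ chosen by the algorithm. An \emph{algorithm with budget $t$} receives $b\ne0$, makes at most $t$ measurements, and returns $\hat x\in\R^n$. Each $Q$, and the output, is a measurable function of $b$, a random seed, and the earlier answers.

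An entry of $A$, a value $u^TAv$, and a residual $a_i^Tx-b_i$ each cost one measurement. For symmetric $A$, so does a value, partial derivative, or directional derivative of
\begin{equation} \label{eq:phi}
\phi(x)=\tfrac12x^TAx-b^Tx .
\end{equation}
A product $Ax$ or $A^Tx$ costs $n$ measurements.

We consider two classes of matrices, each with its usual error criterion and a time constant $\tau$.
\begin{itemize}
\item[-] $\cG(n,\kappa)$ contains the matrices with singular values in $[1/\kappa,1]$. Here $\err=\|A\hat x-b\|/\|b\|$ and $\tau=\kappa$.
\item[-] $\cS(n,\kappa)$ contains the symmetric matrices with eigenvalues in $[1/\kappa,1]$. Here $\err=\|\hat x-x^*\|_A/\|x^*\|_A$ and $\tau=\sqrt\kappa$.
\end{itemize}
In both classes,
\begin{equation} \label{eq:euclid}
\|\hat x-x^*\|\le\kappa\,\|b\|\err .
\end{equation}
The \emph{root-mean-square error} of an algorithm on a class is the supremum of $\|\err\|_{L^2}$ over $A$ in the class and $b\neq0$.

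Kaczmarz methods fit this model through the Gram matrix. A \emph{row-action method} is given $b$ and holds the rows of $A$ as vectors whose coordinates it does not inspect. It may form linear combinations of vectors that it holds, at no cost, and it may evaluate the inner product of any two of them, at unit cost. It returns one of its vectors. All other computation is free. This covers $\RK$, $\ARK$, their block, greedy, and sketched variants, and $\CG$ applied to $AA^T$, all started from zero. Every vector held has the form $A^Ty$ with $y$ known, so every inner product is one measurement $y^TAA^Ty'$ of $AA^T$.

Our proofs apply most directly to very accurate algorithms. To reach the others we use iterative refinement, shown in Algorithm~\ref{alg:refine}. Its test can be carried out by comparing residual norms on $\cG$ and values of $\phi$ on $\cS$.

\begin{algorithm}
\caption{Refinement of an algorithm $\mathcal A$ for $r$ rounds}
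\label{alg:refine}
\begin{algorithmic}[1]
\STATE Initialize $x\leftarrow0$;
\FOR{$r$ rounds, stopping if $Ax=b$}
\STATE Let $h$ be the output of $\mathcal A$ on $(A,b-Ax)$, with a fresh seed;
\STATE Measure $A(x+h)$;
\STATE Set $x\leftarrow x+h$ if this reduces the error;
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{lemma} \label{lem:refine}
If $\mathcal A$ has budget $t$, then Algorithm~\ref{alg:refine} has budget $r(t+n)$. On either class, the following hold for $\epsilon\le1$.
\begin{itemize}
\item[(i)] If $\mathcal A$ has root-mean-square error at most $\epsilon$, its refinement has root-mean-square error at most $\epsilon^r$.
\item[(ii)] If $\mathcal A$ achieves $\err\le\epsilon$ with probability at least $1/2$ on every input, and $r=4s$, its refinement achieves $\err\le\epsilon^s$ with probability at least $1/3$.
\end{itemize}
\end{lemma}
\begin{proof}
The error of $x+h$ is the error of $x$ times the error of $h$ for the input $(A,b-Ax)$. Conditioning on the earlier rounds gives (i). In (ii), the error never increases, and the expected number of failed rounds is at most $2s$. By Markov's inequality, fewer than $3s$ rounds fail with probability at least $1/3$.
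\end{proof}

\section{Convergence Rate} \label{sec:rate}

Our main result limits the mean-square convergence rate of every algorithm. It is proved in Appendix~\ref{app:ms}.

\begin{theorem} \label{thm:ms}
There are absolute constants $c,C>0$ such that the following hold for every $\kappa\ge C$ and every algorithm with budget $t$.
\begin{itemize}
\item[(a)] If $n\ge C\kappa\log n$ and $t\le cn^2$, then
\[
\sup_{A\in\cG(n,\kappa),\,b\ne0}\E(\err^2)\ \ge\ \exp\Big(-C\,\frac{t+n}{n\kappa}\Big).
\]
\item[(b)] If $n\ge C\kappa^{3/2}\log n$ and $t\le cn^2/\kappa$, then
\[
\sup_{A\in\cS(n,\kappa),\,b\ne0}\E(\err^2)\ \ge\ \exp\Big(-C\,\frac{t+n}{n\sqrt\kappa}\Big).
\]
\end{itemize}
\end{theorem}

A mean-square bound leaves open whether an algorithm can be much faster if it is allowed to fail half of the time. The next result, proved in Appendix~\ref{app:prob}, excludes this in high dimension.

\begin{theorem} \label{thm:prob}
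There are absolute constants $c,C>0$ with the following property. For every $\kappa\ge C$ and $\epsilon\in(0,1/2]$ there is an $n_0$ such that, for $n\ge n_0$ and for either class, an algorithm that achieves $\err\le\epsilon$ with probability at least $1/2$ on every input has budget at least $c\,n\tau\log(1/\epsilon)$.
\end{theorem}

\subsection{Comparison with $\CG$}

\begin{corollary} \label{cor:theta}
Let $\kappa\ge C$ and $\epsilon\le1/2$. The least budget that achieves root-mean-square error $\epsilon$ is
\begin{align*}
&\Theta\big(\min\{n^2,\ n\kappa\log(1/\epsilon)\}\big) &&\text{on $\cG(n,\kappa)$, if $n\ge C\kappa\log n$,}\\
&\Theta\big(n\sqrt\kappa\log(1/\epsilon)\big) &&\text{on $\cS(n,\kappa)$, if $n\ge C\kappa^{3/2}\log(n/\epsilon)$.}
\end{align*}
\end{corollary}
\begin{proof}
$\CG$, applied to the normal equations in the first case, needs $O(\tau\log(1/\epsilon))$ iterations of at most $2n$ measurements each. Also, $n^2$ measurements determine $A$. Conversely, a budget $t$ either exceeds the range of Theorem~\ref{thm:ms} or satisfies $t+n\ge cn\tau\log(1/\epsilon)$. The term $n$ can be dropped because $\kappa$ is large.
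\end{proof}

For example, solving systems with condition number of order $n/\log n$ to accuracy $1/n$ takes $\Omega(n^2)$ measurements. Up to a constant, one might as well learn the whole matrix. Dividing our bounds by $n$ recovers the order of the matrix-vector lower bound in \cite{DEM26}.

\subsection{Comparison with $\RK$ and $\ARK$}

\begin{corollary} \label{cor:ark}
Let $m\le n$, $\lambda\le c$, $\epsilon\le1/2$, and $m\ge C\lambda^{-3/2}\log(m/\epsilon)$. Suppose that a row-action method achieves $\E\|\hat x-x^*\|^2\le\epsilon^2\|x^*\|^2$ on every $m\times n$ system with unit rows and $AA^T\succeq\lambda I$. Then it needs
\[
\Omega\big(m\lambda^{-1/2}\log(1/\epsilon)\big)
\]
inner products in the worst case. For $m\ge m_0(\lambda,\epsilon)$, the same holds if the method only achieves $\|\hat x-x^*\|\le\epsilon\|x^*\|$ with probability $1/2$.
\end{corollary}
\begin{proof}
We use the method to solve $Mv=g$ for $M\in\cS(m,1/\lambda)$. Measure the diagonal $D$ of $M$, and put $K=D^{-1/2}MD^{-1/2}$. Then $K$ has unit diagonal, and $K\succeq\lambda I$ because $D\preceq I$. Simulate the method on $A=[K^{1/2},0]$ and $b=D^{-1/2}g$, storing each vector $A^Ty$ as $y$. Each inner product costs one measurement of $M$. If the output is $\hat x=A^T\hat y$, then
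\[
\|\hat x-x^*\|=\|D^{-1/2}\hat y-M^{-1}g\|_M,\qquad \|x^*\|=\|M^{-1}g\|_M .
\]
Now apply Corollary~\ref{cor:theta} or Theorem~\ref{thm:prob}. The $m$ measurements of $D$ are negligible because $\lambda$ is small.
\end{proof}

Table~\ref{tab:counts} summarizes the resulting comparison. The count for $\ARK$ is that of \cite{LW16}, and it matches the lower bound in $m$, $\lambda$, and $\epsilon$ simultaneously.

\begin{table}[ht]
\centering
\begin{tabular}{lc}
\hline
 & Inner products, divided by $\log(1/\epsilon)$\\ \hline\hline
$\RK$ & $O(m/\lambda)$\\
$\CG$ on $AA^T$ & $O(m\|A\|/\sqrt{\lambda})$\\
$\ARK$ & $O(m/\sqrt\lambda)$\\ \hline
Every row-action method & $\Omega(m/\sqrt\lambda)$\\ \hline
\end{tabular}
\caption{Cost of root-mean-square accuracy $\epsilon$ in the range of Corollary~\ref{cor:ark}.}
\label{tab:counts}
\end{table}

\subsection{Comparison with Coordinate and Derivative-Free Methods}

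For the function \eqref{eq:phi} we have $\phi(\hat x)-\phi(x^*)=\frac12\|\hat x-x^*\|_A^2$. So, in the range of Corollary~\ref{cor:theta}, minimizing a quadratic with condition number $\kappa$ takes $\Omega(n\sqrt\kappa\log(1/\epsilon))$ exact function values or directional derivatives. This matches the rates of \cite{Nes12,LS13,NSp17}, which hold for all smooth strongly convex functions.

The bound extends to unequal coordinate constants. Suppose we know that $A\succeq\lambda I$ and $A_{ii}\le L_i$, where $L_1\ge\dots\ge L_n\ge\lambda$. The matrices $\mathrm{diag}(L_kM,\lambda I)$ with $M\in\cS(k,L_k/\lambda)$ satisfy these conditions. Hence $\Omega(k\sqrt{L_k/\lambda}\,\log(1/\epsilon))$ measurements are needed for every $k$ to which Corollary~\ref{cor:theta} applies. Since
\[
\sum_{i=1}^n\sqrt{L_i/\lambda}\le(1+\log n)\max_k\,k\sqrt{L_k/\lambda},
\]
the rates of \cite{AQRY16,NSt17} are optimal up to a factor $O(\log n)$ whenever the maximizing $k$ is one of these.

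\subsection{What Is Not Proved}

For positive definite matrices, our tight bound stops near $\kappa=n^{2/3}$, where the eigenvalues at the edge of a Gaussian spectrum become too sparse. The range from there to $\kappa=n^2$ remains open. We have not estimated $n_0$ in Theorem~\ref{thm:prob} or optimized any constants. Corollary~\ref{cor:ark} makes no claim for $m\gg n$. Finally, we count measurements and not arithmetic operations, so our bounds do not limit the running time of a method that reads every entry of $A$.

\appendix

\section{Proof of Theorem~\ref{thm:ms}} \label{app:ms}

We first describe the hard instance. Let $d=\lfloor n/2\rfloor\ge16$. Let $\mathbb H$ be the real Euclidean space of $d\times d$ complex Hermitian matrices with inner product $\tr(XY)$. Choose $W$ so that $\sqrt d\,W$ is a standard Gaussian vector in $\mathbb H$. This is the Gaussian unitary ensemble. Put $\gamma=6/\kappa$, and set
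\begin{align*}
z&=i\gamma, & \theta&=1, & \rho&=\gamma &&\text{for the class }\cG,\\
z&=2+2\gamma, & \theta&=\gamma, & \rho&=\sqrt\gamma &&\text{for the class }\cS.
\end{align*}
We take $\kappa$ so large that $\rho\le1/100$. In both cases,
\[
1/\tau\le\rho\le6/\tau,\qquad \gamma\le\rho,\qquad \rho\theta\le\min\{\theta^{3/2},\gamma\}.
\]

Let $B=(z-W)/6$, and give the algorithm the input
\[
A=\begin{bmatrix}\re B&-\im B\\ \im B&\re B\end{bmatrix},\qquad b=e_1,
\]
with a diagonal entry $1$ appended to $A$ if $n$ is odd. On the event $\Omega=\{\|W\|\le2+\theta\}$, the singular values of $z-W$ lie in $[\gamma,6]$, and $A$ belongs to the class under study. Define
\[
f(x)=\frac{\mathbf 1\{|x|\le2+\theta\}}{z-x},\qquad\text{so that}\quad |f|\le1/\gamma .
\]
Identify the first $2d$ real coordinates with $\mathbb C^d$. On $\Omega$, the solution is then $6f(W)e_1$.

The entries of $A$ are real affine functions of $W$. So each measurement of $A$ can be answered with one measurement $\tr(QW)$, where $Q\in\mathbb H$. By Gram--Schmidt, and by adding unused measurements if necessary, we may assume that an algorithm with budget $t\le d^2$ uses exactly $t$ orthonormal matrices $Q_1,\dots,Q_t$. Let $\cP$ be the projection onto their span, extended complex linearly. Let $\cF$ be the $\sigma$-field generated by the seed and the answers.

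Let $W'$ be an independent copy of $W$. The \emph{Wick transform} of a polynomial $p$ in the entries of a complex matrix is
\[
p^\diamond(X)=\E\,p(X+iW').
\]
We also define
\[
Z=\cP(W+iW')=\frac1{\sqrt d}\sum_{s=1}^t\zeta_sQ_s,\qquad \zeta_s=\sqrt d\,\tr\big(Q_s(W+iW')\big).
\]
Five lemmas prepare the proof. The first shows that, for our purposes, adaptivity affects only the directions $Q_s$ and not the size of $Z$.

\begin{lemma} \label{lem:wick}
The real and imaginary parts of $\zeta_1,\dots,\zeta_t$ are independent $N(0,1)$ variables, independent of the seed. In particular, $d\|Z\|_F^2$ has the $\chi^2$ distribution with $2t$ degrees of freedom. For every polynomial $p$,
\[
\E[p^\diamond(W)\mid\cF]=\E[p(Z)\mid\cF].
\]
\end{lemma}
\begin{proof}
Suppose that, given the seed and the first $s$ answers, the component of $\sqrt d\,W$ orthogonal to $Q_1,\dots,Q_s$ is a standard Gaussian on that complement. The matrix $Q_{s+1}$ is a unit vector in the complement and is determined by the conditioning. So $\re\zeta_{s+1}$ is $N(0,1)$, and the same property holds for $s+1$. Given $\cF$, the variables $\im\zeta_s$ are coordinates of $\sqrt d\,W'$ along fixed orthonormal directions. This proves the first claim.

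Given $\cF$ and $Z$, the matrix $\Xi=(I-\cP)(W+iW')$ is a linear combination of fixed matrices with independent, circularly symmetric complex Gaussian coefficients. Hence $\Xi$ and $e^{i\varphi}\Xi$ have the same conditional law for every real $\varphi$. Averaging over $\varphi$ shows that $p(Z+\Xi)$ has conditional mean $p(Z)$.
\end{proof}

Define polynomials $c_k$ and random variables $C_k$ by
\[
\det(I-uX)=\sum_{k=0}^du^kc_k(X),\qquad C_k=c_k^\diamond(W).
\]
The next lemma says that $C_k$ is hidden from the algorithm when $k$ is much larger than $t/d$.

\begin{lemma} \label{lem:hidden}
If $Q_1=I/\sqrt d$, then $\E\big|\E[C_k\mid\cF]\big|^2\le4^{-k}e^{16+16t/d}$.
\end{lemma}
\begin{proof}
Applying $\sigma^2\le e^{\sigma^2-1}$ to each singular value of $I-uZ$ gives
\[
|\det(I-uZ)|^2\le\exp\big(\|I-uZ\|_F^2-d\big)=\exp\big(-2\re(u\tr Z)+|u|^2\|Z\|_F^2\big).
\]
Here $\tr Z=\zeta_1$, since the other $Q_s$ are orthogonal to $I$. For $g\sim N(0,1)$ and $\alpha<1/2$,
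\[
\E e^{\beta g+\alpha g^2}=(1-2\alpha)^{-1/2}e^{\beta^2/(2-4\alpha)}.
\]
So for $|u|=2$, Lemma~\ref{lem:wick} and $d\ge16$ give
\[
\E|\det(I-uZ)|^2\le(1-8/d)^{-t}\exp\Big(\frac8{1-8/d}\Big)\le e^{16t/d+16}.
\]
By Parseval's identity on the circle $|u|=2$, the same bound holds for $4^k\E|c_k(Z)|^2$. Lemma~\ref{lem:wick} and Jensen's inequality finish the proof.
\end{proof}

We now compute the correlation of $C_k$ with the solution. Let $\mu=N(0,1/d)$. Let $H_a$ be its monic orthogonal polynomials, with $h_a=\int H_a^2\,d\mu=a!/d^a$, and put $\psi_a=H_a/\sqrt{h_a}$. Then
\begin{equation} \label{eq:rec}
x\psi_a=\beta_{a+1}\psi_{a+1}+\beta_a\psi_{a-1},\qquad\beta_a=\sqrt{a/d}.
\end{equation}

\begin{lemma} \label{lem:hermite}
For $1\le k\le d$, the variable $\Psi_k=C_k\sqrt{h_{d-k}/h_d}$ is real and has $\E\Psi_k^2=1$. For every bounded measurable $g$,
\[
\E[\Psi_k\,g(W)_{11}]=\pm\frac1d\int g\,\psi_d\psi_{d-k}\,d\mu,\qquad
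\E\tr g(W)=\sum_{a<d}\int g\,\psi_a^2\,d\mu .
\]
\end{lemma}
\begin{proof}
Let $\partial_{ab}=\partial/\partial X_{ab}$. The Laplacian of $\mathbb H$ is $\Delta=\sum_{a,b}\partial_{ab}\partial_{ba}$, and $p^\diamond=e^{-\Delta/2d}p$. The determinant is annihilated by $\partial_{aa}^2$, and for $a\neq b$ by $\partial_{ab}\partial_{ba}+\partial_{aa}\partial_{bb}$. Therefore $\Delta\det(y-X)=-\partial_y^2\det(y-X)$, and
\[
\sum_ky^{d-k}C_k=e^{\partial_y^2/2d}\det(y-W).
\]
The operator $e^{-\partial_y^2/2d}$ maps $y^a$ to $H_a(y)$, so
\begin{equation} \label{eq:charpoly}
\det(y-W)=\sum_{k=0}^dH_{d-k}(y)\,C_k .
\end{equation}

Let $\lambda_1,\dots,\lambda_d$ be the eigenvalues of $W$ in random order, and for $0\le k\le d$ put
\[
S_k=\frac1{\sqrt{d!}}\det\big[\psi_a(\lambda_l)\big]_{a\in\{0,\dots,d\}\setminus\{d-k\},\ 1\le l\le d}.
\]
The eigenvalues have density $S_0^2$ with respect to $\mu^{\otimes d}$ \cite[Section 3.2]{AGZ10}. Write the Vandermonde determinant of $(\lambda_1,\dots,\lambda_d,y)$ in the basis $H_0,\dots,H_d$ and expand it along the entries containing $y$. Comparing with \eqref{eq:charpoly} gives $\Psi_kS_0=\pm S_k$. Hence $\E\Psi_k^2=\int S_k^2\,d\mu^{\otimes d}=1$, and
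\[
\E[\Psi_k\tr g(W)]=\pm\int S_kS_0\sum_lg(\lambda_l)\,d\mu^{\otimes d}.
\]
Expand both determinants over permutations. By orthonormality, a term containing $g(\lambda_l)$ survives only if the two indices agree in each of the other $d-1$ variables. The index sets of $S_k$ and $S_0$ differ only in $d$ and $d-k$, so the integral is $\pm\int g\psi_d\psi_{d-k}\,d\mu$. The same expansion of $S_0^2$ gives the formula for $\E\tr g(W)$. Finally, unitary invariance shows that $\E[\Psi_kg(W)_{11}]=d^{-1}\E[\Psi_k\tr g(W)]$.
\end{proof}

\begin{lemma} \label{lem:tail}
Let $\delta=4\exp(-d\theta^{3/2}/6)$. Then $\int_{|x|>2+\theta}\psi_a^2\,d\mu\le\delta^2$ for all $a\le d$, and $\Prob(\Omega^c)\le d\delta^2$.
\end{lemma}
\begin{proof}
Let $L=\lfloor\theta d/2\rfloor$. Let $J$ be the tridiagonal matrix of the recurrence \eqref{eq:rec} on the indices $0,\dots,d+L$. Then $\|J\|\le2\sqrt{1+L/d}\le2+\theta/2$. Take $q(x)=T_L(x/(2+\theta/2))$, where $T_L$ is the Chebyshev polynomial of the first kind. Since $a+L\le d+L$, the coefficients of $q\psi_a$ in the basis $\psi_0,\psi_1,\dots$ form column $a$ of $q(J)$. Thus $\int q^2\psi_a^2\,d\mu\le\|q(J)\|^2\le1$. For $|x|>2+\theta$,
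\[
|q(x)|\ge T_L(1+\theta/5)\ge\tfrac12\big(1+\sqrt{2\theta/5}\big)^L\ge\tfrac12e^{0.48L\sqrt\theta}\ge1/\delta .
\]
This proves the first claim. The second follows from the formula for $\E\tr g(W)$ in Lemma~\ref{lem:hermite}.
\end{proof}

\begin{lemma} \label{lem:green}
Let $\ell=\lfloor\theta d/200\rfloor$, and suppose that $\rho\ell\ge10\log d$. Then
\begin{equation} \label{eq:sizes}
\delta\le4e^{-33\rho\ell},\qquad 1/\rho\le1/\gamma\le d\le e^{\rho\ell/10},
\end{equation}
and $\big|\int f\psi_d\psi_{d-k}\,d\mu\big|\ge e^{-7\rho\ell}$ for some $k\in\{\ell,\ell+1\}$.
\end{lemma}
\begin{proof}
The bounds \eqref{eq:sizes} follow from $200\rho\ell\le\rho\theta d\le d\min\{\theta^{3/2},\gamma\}$.

Put $G_a=\int f\psi_d\psi_a\,d\mu$. The function $(z-x)f(x)$ is the indicator of $|x|\le2+\theta$. So \eqref{eq:rec}, orthogonality, and Lemma~\ref{lem:tail} give
\begin{equation} \label{eq:Grec}
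|zG_a-\beta_{a+1}G_{a+1}-\beta_aG_{a-1}|\le\delta\qquad(a<d).
\end{equation}
On $|x|\le2+\theta$ we have $-\im f\ge\gamma/10$ for the class $\cG$, and $f\ge1/6$ for the class $\cS$. In both cases $|G_d|\ge\gamma/11$.

We construct numbers $M_a$ for $d-\ell\le a\le d$ with
\begin{equation} \label{eq:Mrec}
|G_a|\le M_a\le\frac3\rho\max\{|G_a|,|G_{a-1}|\},\qquad M_{a+1}\le e^{6\rho}\Big(M_a+\frac\delta\rho\Big)\quad(a<d).
\end{equation}
In this range of indices, $1/2\le\beta_a\le1$.

For $\cG$, take $M_a=\max\{|G_a|,|G_{a-1}|\}$. Since $|z|=\rho$ and $\beta_a\le\beta_{a+1}$, the bound \eqref{eq:Grec} gives $|G_{a+1}|\le(1+2\rho)M_a+2\delta$. This proves \eqref{eq:Mrec}.

For $\cS$, put $D_a=\beta_a(G_a-G_{a-1})$ and $M_a=|G_a|+|D_a|/\rho$. Here $\beta_a\ge a/d\ge1-\gamma$, so $0\le z-\beta_a-\beta_{a+1}\le4\rho^2$. The bound \eqref{eq:Grec} now gives
\[
|D_{a+1}|\le|D_a|+4\rho^2|G_a|+\delta,\qquad |G_{a+1}|\le|G_a|+2|D_{a+1}|.
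\]
Therefore
\[
M_{a+1}\le(1+2\rho)\big(|G_a|+|D_{a+1}|/\rho\big)\le(1+2\rho)\big((1+4\rho)M_a+\delta/\rho\big),
\]
which again proves \eqref{eq:Mrec}.

Iterating \eqref{eq:Mrec} gives $\gamma/11\le e^{6\rho\ell}(M_{d-\ell}+\ell\delta/\rho)$. With \eqref{eq:sizes}, we conclude that
\[
\max\{|G_{d-\ell}|,|G_{d-\ell-1}|\}\ge\frac{\gamma\rho}{33}\,e^{-6\rho\ell}-\frac{\ell\delta}3\ge e^{-7\rho\ell}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ms}]
For suitable constants, the hypotheses of either part imply that $\rho\ell\ge10\log d$ and $t+n\le\ell d/100$. Let $\epsilon$ be the root-mean-square error of the algorithm. We may assume that $\epsilon\le1$. Refine the algorithm for
\[
r=\Big\lfloor\frac{\ell d}{100(t+n)}\Big\rfloor\ge\frac{\ell d}{200(t+n)}
\]
rounds, and run it on the hard instance after first measuring $\tr W$. The total budget is at most $\ell d/64$. By Lemma~\ref{lem:refine}, the root-mean-square error on the class is at most $\epsilon^r$.

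Let $\hat s$ be the first complex coordinate of $\hat x/6$, projected onto the disk of radius $1/\gamma$. This disk contains $f(W)_{11}$. By \eqref{eq:euclid}, we have $|\hat s-f(W)_{11}|\le\err/\gamma$ on $\Omega$. Off $\Omega$ the difference is at most $2/\gamma$. Lemma~\ref{lem:tail} therefore gives
\begin{equation} \label{eq:close}
\|\hat s-f(W)_{11}\|_{L^2}\le\gamma^{-1}\big(\epsilon^r+2\sqrt d\,\delta\big).
\end{equation}

Take $k$ from Lemma~\ref{lem:green}. Since $k\le d/8$, we have $h_d/h_{d-k}\ge(7/8)^k$. Lemma~\ref{lem:hidden} then gives
\[
\big\|\E[\Psi_k\mid\cF]\big\|_{L^2}\le(2/7)^{k/2}e^{8+\ell/8}\le e^{8-3\ell/8}\le e^{8-37\rho\ell}.
\]
The estimate $\hat s$ is $\cF$-measurable, so
\begin{equation} \label{eq:uncorr}
|\E[\Psi_k\hat s]|\le\gamma^{-1}e^{8-37\rho\ell}.
\end{equation}
On the other hand, Lemmas~\ref{lem:hermite} and~\ref{lem:green} give $|\E[\Psi_kf(W)_{11}]|\ge d^{-1}e^{-7\rho\ell}$. Combine this with \eqref{eq:close}, \eqref{eq:uncorr}, and the Cauchy--Schwarz inequality, and then use \eqref{eq:sizes}:
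\[
\epsilon^r\ge\frac\gamma d\,e^{-7\rho\ell}-e^{8-37\rho\ell}-2\sqrt d\,\delta\ge e^{-8\rho\ell}.
\]
Hence $\epsilon\ge\exp(-1600\rho(t+n)/d)$. Since $\rho\le6/\tau$ and $d\ge n/3$, both parts follow.
\end{proof}

\section{Proof of Theorem~\ref{thm:prob}} \label{app:prob}

We keep the hard instance and notation of Appendix~\ref{app:ms}, and let $d\to\infty$ with the other parameters fixed. In place of $\Psi_k$ we use the vector
\[
Y_j=p^\diamond(W),\qquad p(X)=X^je_1 .
\]
Its inner product with the solution concentrates, which lets us restrict attention to the event that the algorithm succeeds.

\begin{lemma} \label{lem:power}
Fix $j$ and $T$. Uniformly over algorithms with budget $t\le Td$,
\[
\big\|\E[Y_j\mid\cF]\big\|_{L^2}\le2^{-j}e^{1+8T}+o(1).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:wick}, it suffices to bound $\|Z^j\|_{L^2}$. The same lemma shows that every moment of $\|Z\|_F$ is bounded as $d\to\infty$.

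We first show that $\tr Z^l\to0$ for $l\ge2$. Put $Z_s=d^{-1/2}\sum_{a\le s}\zeta_aQ_a$. The matrix $Q_s$ is determined by the seed and $\zeta_1,\dots,\zeta_{s-1}$, while $\zeta_s$ is independent of these and circularly symmetric. Hence $p(Z_s)$ is a martingale for every polynomial $p$. For a polynomial $q$ in one variable, the identity $\E|\zeta_s|^{2a}=2^aa!$ and the orthogonality of the powers of $\zeta_s$ give
\[
\E|q(\zeta_s)-q(0)|^2\le2\,\E|q'(\zeta_s)|^2 .
\]
Apply this to each increment of the martingale $\tr Z_s^l$:
\[
\E|\tr Z^l|^2\le\frac{2l^2}d\sum_{s=1}^t\E|\tr(Q_sZ_s^{l-1})|^2
\le\frac{2l^2}d\sum_{s=1}^t\E|\tr(Q_sZ^{l-1})|^2
\le\frac{2l^2}d\,\E\|Z^{l-1}\|_F^2 .
\]
The second step is Jensen's inequality for the martingale $Z_s^{l-1}$, and the third is Bessel's inequality. The right side is $O(1/d)$. Since also $|\tr Z^l|\le\|Z\|_F^l$, interpolation shows that $\tr Z^l\to0$ in $L^q$ for every finite $q$.

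Now consider the entire matrix function
\[
F(u)=e^{u\tr Z}\adj(I-uZ)=\exp\Big(-\sum_{l\ge2}\frac{u^l}l\tr Z^l\Big)\sum_{a\ge0}u^aZ^a,
\]
where the second form holds for small $u$. By the previous paragraph, the coefficient $F_j$ of $u^j$ satisfies $\|F_j-Z^j\|_{L^2}\to0$. The norm of the adjugate is the product of the $d-1$ largest singular values. As in Lemma~\ref{lem:hidden}, this gives $\|F(u)\|^2\le\exp(1+|u|^2\|Z\|_F^2)$. Cauchy's estimate on $|u|=2$ yields
\[
\E\|F_j\|^2\le4^{-j}e\,(1-8/d)^{-t}\le4^{-j}e^{1+16T}. \qedhere
\]
\end{proof}

\begin{lemma} \label{lem:cheb}
Let $\xi$ be the root of $\xi+1/\xi=z$ with $|\xi|<1$. Then $|\xi|\ge e^{-2\rho}$. For fixed $j$, we have $\|Y_j\|_{L^2}\to1$ and $Y_j^*f(W)e_1\to\xi^{j+1}$ in $L^1$.
\end{lemma}
\begin{proof}
We have $\log(1/|\xi|)=\operatorname{arsinh}(\gamma/2)$ for $\cG$ and $\log(1/|\xi|)=\operatorname{arcosh}(1+\gamma)$ for $\cS$. Both are at most $2\rho$.

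Put $X=W+iW'$, and let $\E'$ denote expectation over $W'$. An orthonormal basis $\{E_\alpha\}$ of $\mathbb H$ satisfies $\sum_\alpha E_\alpha ME_\alpha=(\tr M)I$. So Gaussian integration by parts gives, for $j\ge1$,
\[
Y_{j+1}=WY_j-Y_{j-1}-\sum_{a=1}^{j-1}\E'\big[d^{-1}(\tr X^a)\,X^{j-1-a}e_1\big].
\]
The matrix $X$ has independent, circularly symmetric Gaussian entries of variance $2/d$, and $\|X\|$ and $\|W\|$ have bounded moments. For $a\ge1$, the trace $\tr X^a$ has mean zero, and it has bounded variance by the Gaussian Poincar\'e inequality. Thus the sum tends to zero in every $L^q$. Since $Y_0=e_1$ and $Y_1=We_1$, induction gives
\[
\|Y_j-U_j(W/2)e_1\|_{L^2}\to0,
\]
where $U_j$ is the Chebyshev polynomial of the second kind.

By Wigner's theorem \cite{AGZ10} and unitary invariance, the spectral measure of $W$ at $e_1$ converges in probability to the semicircle law on $[-2,2]$. The polynomials $U_a(x/2)$ are orthonormal for this law, and $f(x)=\sum_{a\ge0}\xi^{a+1}U_a(x/2)$ on its support. Both limits follow, the bounded moments of $\|W\|$ supplying uniform integrability.
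\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prob}]
Let $L=\log(1/\epsilon)$ and $c_0=10^{-5}$, and take $\kappa$ so large that $c_0\tau\log2\ge1$. Suppose that, for infinitely many $n$, some algorithm with budget $t\le c_0n\tau L$ has the stated guarantee. Fix a large integer $s$, depending only on $\kappa$ and $\epsilon$, and refine the algorithm for $4s$ rounds. Its budget is then at most $Td$, where $T=24c_0s\tau L$. Put $j=\lfloor sL/(4\rho)\rfloor$. Since $\rho\le\min\{6/\tau,1/100\}$, for large $s$ we have
\begin{equation} \label{eq:choice}
8T\le j/4,\qquad 2^{-j}e^{8T}\le\epsilon^s,\qquad |\xi|^{j+1}\ge\tfrac34\epsilon^{s/2}.
\end{equation}

Let $\cE$ be the event that $\|A\hat x-b\|\le\kappa\epsilon^s$ and $\|\hat x\|\le2\kappa$. The refined algorithm knows $A\hat x$, so $\cE\in\cF$. On $\Omega$, the bound $\err\le\epsilon^s$ implies $\cE$ when $s$ is large. Lemmas~\ref{lem:refine} and~\ref{lem:tail} therefore give $\Prob(\cE)\ge1/3-o(1)$.

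Let $\hat v\in\mathbb C^d$ correspond to $\hat x/6$. It is $\cF$-measurable and has norm at most $\kappa$ on $\cE$. By Lemma~\ref{lem:power} and \eqref{eq:choice},
\[
|\E[\mathbf 1_{\cE}\,Y_j^*\hat v]|\le e\kappa\epsilon^s+o(1).
\]
On $\cE\cap\Omega$ we have $\|\hat v-f(W)e_1\|\le\kappa^2\epsilon^s$, and $\Prob(\Omega^c)\to0$. So Lemma~\ref{lem:cheb} gives
\[
|\E[\mathbf 1_{\cE}\,Y_j^*\hat v]|\ge\tfrac13|\xi|^{j+1}-\kappa^2\epsilon^s-o(1).
\]
Letting $n\to\infty$ and using \eqref{eq:choice}, we obtain $\frac14\epsilon^{s/2}\le(e\kappa+\kappa^2)\epsilon^s$. This is false for large $s$.
\end{proof}

\end{document}
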